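\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def\ep{\varepsilon}
\def\si{\sigma}
\def\de{\delta}
\def\be{\beta}
\def\ti{\tilde}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Sc{{\rm R}}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\Ricci}{Ric}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\claim}[1]{\medskip\noindent{\bf Claim (#1).}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}

\begin{document}
\title[Non-uniqueness for the Ricci flow in dimension three]{Non-uniqueness of complete Ricci flows in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every non-compact three-manifold we construct a smooth complete metric from which uncountably many smooth complete Ricci flows start. They all have bounded curvature at each positive time. Hence the uniqueness theorem of P. Topping for surfaces has no analogue in dimension three, or in any higher dimension.
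\end{abstract}

\maketitle

\section{Introduction}
By a \emph{solution} to Ricci flow we mean a family of metrics with $\partial_t g=-2\Ricci(g)$ on a connected manifold without boundary, which is smooth in space and time up to $t=0$ and complete at every time, including $t=0$. No curvature bound is part of the definition. A complete metric of bounded curvature is the initial value of exactly one solution of bounded curvature \cite{Sh,CZ}, which we call its \emph{Shi solution}.

P. Topping \cite{To2} proved that two solutions on a surface which agree at time zero agree at all times, with no further hypothesis. This property is known as strong uniqueness. In dimension three it was proved by B.-L. Chen \cite{Ch} for initial metrics of bounded non-negative sectional curvature, and by M.-C. Lee \cite{Le} for uniformly non-collapsed initial metrics with $\Ricci\geq0$, in both cases for a short time. Lee also proved uniqueness in all dimensions among solutions with $|\Riem|\leq C/t$.

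These results are accompanied by local estimates, which say that the geometry at infinity has little power over a given ball. See the work of Chen \cite{Ch} and M. Simon \cite{Si2} in dimensions two and three, and that of Simon and Topping \cite{ST}. Recently S. Huang and Z. Peng \cite{HP1,HP2} extended G. Perelman's pseudolocality theorem to all solutions. They deduced short time strong uniqueness when the initial Ricci curvature and injectivity radius are bounded from below.

One may therefore ask whether the hypotheses on the initial metric can be dropped in dimension three, as they can on surfaces. We show that they cannot.

\begin{theorem}\label{main}
Let $(M^3,g_*)$ be non-compact with bounded geometry, assume that its Shi solution exists on $[0,T_*]$, and let $Y\subset M$ be compact. Then there are a smooth complete metric $g_0$ with $g_0=g_*$ on $Y$, a time $t_*\in(0,T_*]$, and solutions $(M,g^s(t))_{t\in[0,T_*]}$, $s\in[0,1]$, such that
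\begin{itemize}
\item $g^s(0)=g_0$ for all $s$,
\item $g^s(t)$ has bounded curvature on $M\times[\tau,T_*]$ for every $\tau>0$,
\item uncountably many of the manifolds $(M,g^s(t_*))$ are pairwise non-isometric.
\end{itemize}
\end{theorem}

\begin{remark}
Every manifold carries a metric of bounded geometry \cite{MN}, so the theorem applies to all non-compact three-manifolds. The metric $g_0$ is collapsed at infinity and its curvature is unbounded. By \cite{Le}, at most one solution starting from $g_0$ satisfies $|\Riem|\leq C/t$.
\end{remark}

Taking products, we see that two is the only dimension $n\geq2$ in which strong uniqueness holds for all initial metrics.

\begin{theorem}\label{alldim}
For every $n\geq3$ there is a smooth complete metric on $\R^n$ which is the initial value of uncountably many pairwise non-isometric solutions, each defined for all $t\in[0,\infty)$.
\end{theorem}

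\begin{remark}
The idea is as follows. A hyperbolic cusp on a surface produces area at the rate $4\pi$. If it is closed off by a very thin cigar of area $4\pi\si$, then the cigar retracts, and production stops at time $\si$. We place such a cusp along a knot, and shrink the longitude deep inside the cusp. Then $\si$ is the same all along the knot, and can be set by changing the metric over any one short arc. Where the knot is tightly coiled, the area produced is seen on a large scale as a change of the initial metric.

In this way a change of the metric in one region can be imitated by a change, of the same form, in a far more distant region. Repeating this, we move the change off to infinity, while its effect remains.
\end{remark}

\begin{remark}
Contracting cusps were introduced by Topping \cite{To1}, and thin cigars of prescribed area were used as clocks by G. Giesen and Topping \cite{GT}. We control the region of large curvature with the inequality of G. Anderson and B. Chow \cite{AC}, which R. Bamler and B. Kleiner \cite{BK} applied to non-linear stability. Flows with the symmetry of Section \ref{torus} were studied by J. Lott and N. Sesum \cite{LS}. Using enclosed area as a coordinate for barriers is in the spirit of B. Andrews and P. Bryan \cite{AB}.
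\end{remark}

\section{A bound for the distance to an approximate solution}

\noindent{\bf Notation}
\begin{itemize}
\item[] $\Sc$ is the scalar curvature, and $\Box=\partial_t-\Delta_{g(t)}$.
\item[] $\Riem(h,h)=R_{ikjl}h_{ij}h_{kl}$, with the sign for which $\Riem(g,g)=\Sc$.
\item[] A complete metric has \emph{bounded geometry} if each $|\nabla^k\Riem|$ is bounded and the injectivity radius is bounded away from zero.
\item[] $c,C,C_k$ are positive constants which may change from line to line, and $A\sim B$ means $C^{-1}A\leq B\leq CA$.
\item[] $\kappa:\R\to[0,1]$ is a fixed smooth non-decreasing function, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac34,\infty)$.
\end{itemize}
We use Shi's derivative estimates, the doubling time and distance distortion estimates, and Hamilton's compactness theorem \cite{Sh,Ha1,Ha2} without further reference.

A \emph{background} is a smooth family $\bar g(t)$, $t\in[0,T]$, of metrics of uniformly bounded geometry on $M^3$, whose error
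$$E=\partial_t\bar g+2\Ricci(\bar g)$$
is bounded together with each of its derivatives. Norms, derivatives and curvatures refer to $\bar g(t)$. The Ricci--DeTurck flow $g=\bar g+h$ is
$$\partial_tg=-2\Ricci(g)+\mathcal L_Xg,\qquad X^k=g^{ij}\big(\Gamma(g)-\Gamma(\bar g)\big)^k_{ij}.$$
If $\Phi_t$ is the flow of $-X$, with $\Phi_0={\rm id}$, then $\Phi_t^*g(t)$ is the Shi solution of $g(0)$.

We recall the standard theory, see \cite{Sh}, \cite{Si1} and \cite[Appendix A]{BK}. There is an $\ep_0>0$ with the following properties. If $h(0)$ and its derivatives are bounded, the flow exists as long as $\sup|h|<\ep_0$. During this time $|X|\leq C|\nabla h|$, and with $\mathcal D=\partial_t-g^{ab}\nabla_a\nabla_b$ we have
\begin{equation}\label{hsq}
\begin{split}
\mathcal D|h|^2\leq{}&-(2-C|h|)g^{ab}\langle\nabla_ah,\nabla_bh\rangle+4\Riem(h,h)\\
&+C|\Riem||h|^3+C|E||h|.
\end{split}
\end{equation}
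Suppose that on $[t-r^2,t]$ we have $|h|\leq\de<\ep_0$, $r^{2+k}|\nabla^k\Riem|\leq C_k$ and $r^{2+k}|\nabla^kE|\leq C_k\de$ for all $k$. Then interior estimates give
\begin{equation}\label{interior}
|\nabla^kh(t)|\leq C_k'\,\de\, r^{-k}.
\end{equation}
The constants do not depend on the injectivity radius, since one can lift to a ball in a tangent space. The maximum principle applied to \eqref{hsq} gives our first estimate.

\begin{lemma}\label{gronwall}
As long as the right hand side is less than $\ep_0$, the flow exists and
$$\sup|h(t)|\leq C\exp\Big(C\int_0^t\sup|\Riem|\Big)\Big(\sup|h(0)|+\int_0^t\sup|E|\Big).$$
\end{lemma}

In dimension three the exponential loss can be replaced by a polynomial one.

\begin{lemma}\label{stab}
Given $T$ and $(C_k)_{k\geq0}$, there are $\be_0>0$ and $(C_k')$ such that the following holds. Let $\be:[0,T']\to(0,\be_0]$ be smooth, with $T'\leq T$ and $0\leq\be'\leq C_0$. Assume that $|h(0)|\leq\be(0)^{31}$, and that for all $k$
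$$\Sc\geq-C_0,\qquad|\nabla^k\Riem|\leq C_k\be^{-2-k},\qquad|\nabla^kE|\leq C_k\be^{31}.$$
Then the flow exists on $[0,T']$, and $|\nabla^kh|\leq C_k'\be^{28}\min(\be,\sqrt t)^{-k}$ for all $k\geq0$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the maximum of $\Riem(h,h)$ over unit symmetric tensors at a point. We first recall why
\begin{equation}\label{ac}
\Sc\lambda\leq|\Ricci|^2,
\end{equation}
which is the inequality of \cite{AC}. Diagonalise a maximising tensor. Let $e_1,e_2,e_3$ be the elementary symmetric functions of the sectional curvatures of the three coordinate planes, and let $S=e_1^2-2e_2$. Then $\Sc=2e_1$, $|\Ricci|^2\geq e_1^2+S$, and $\lambda$ is a root of $p(x)=x^3-Sx-2e_3$.

We claim that $2e_1x\leq e_1^2+S$ for every root $x$. Changing all signs if necessary, we may assume $e_1>0$. The number $x_0=(e_1^2+S)/(2e_1)$ is at least $\max(\sqrt S,\frac23e_1)$. So $p$ increases on $[x_0,\infty)$, and $p(x_0)=x_0e_2^2/e_1^2-2e_3\geq0$ because $e_2^2\geq3e_1e_3$. This proves \eqref{ac}.

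Put $P=\Sc+C_0+1\geq1$. We have $|\lambda|\leq C_*|\Ricci|$ for a universal $C_*$. If $|\Ricci|\geq C_*P$, then $P\lambda\leq|\Ricci|^2$. Otherwise $\lambda\leq C_*^2P$, and we use \eqref{ac}. In both cases
\begin{equation}\label{ac2}
P\lambda\leq|\Ricci|^2+CP.
\end{equation}
By \eqref{hsq} and Kato's inequality, wherever $h\neq0$,
\begin{equation}\label{hnorm}
\mathcal D|h|\leq2\lambda|h|+C\big(|\nabla|h||^2+|\Riem||h|^2+|E|\big).
\end{equation}
Let $\eta=e^{At}\be^{31}$ and $\be_0\leq e^{-AT}$, so that $\eta'\geq A\eta$ and $\be^{31}\leq\eta\leq\be^{30}$. As long as $|h|\leq2\eta P$, we have
$$\mathcal DP\geq2|\Ricci|^2-C\big(|\nabla^2E|+|\Riem||E|+|h||\nabla^2\Sc|\big)\geq2|\Ricci|^2-C.$$
Hence $\mathcal D(\eta P)\geq2\lambda\eta P+(A-C)\eta P$ by \eqref{ac2}. Also
$$|\nabla(\eta P)|^2+|\Riem|(\eta P)^2+|E|\leq C\eta^2\be^{-6}+C\be^{31}\leq C\eta P.$$
For large $A$, the function $\eta P$ is therefore a supersolution of \eqref{hnorm}. The comparison principle gives $|h|\leq\eta P\leq C\be^{28}$, and this is less than $\ep_0$ if $\be_0$ is small. Now apply \eqref{interior} with $r=c\min(\be,\sqrt t)$.
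\end{proof}

To build backgrounds with such small errors we glue exact solutions, using the following consequence of B. Kotschwar's energy method \cite{Ko}.

\begin{lemma}\label{local}
Let $g(t),\ti g(t)$, $t\in[0,T]$, solve the Ricci flow equation on a relatively compact ball $B=B_{g(0)}(x,r)$, $r\geq2$, with $g(0)=\ti g(0)$. Assume that both satisfy $|\nabla^k\Riem|\leq C_k$ for all $k$. Then for all $k$ and $j$,
$$|\nabla^k(g-\ti g)|(x,t)\leq Ce^{-jr},$$
where $C$ depends only on $k$, $j$, the $C_i$ and an upper bound for $T$.
\end{lemma}

\begin{proof}
The tensors $h=g-\ti g$, $A=\nabla-\ti\nabla$ and $S=\Riem-\widetilde{\Riem}$ are bounded with all derivatives. By \cite{Ko} they satisfy
\begin{gather*}
|\partial_th|\leq C|S|,\qquad|\partial_tA|\leq C(|h|+|A|+|\nabla S|),\\
|\partial_tS-\Delta S-{\rm div}\,V|\leq C(|h|+|A|+|S|),\qquad|V|\leq C(|h|+|A|).
\end{gather*}
Let $f=(e^{-jd_{g(0)}(x,\cdot)}-e^{-jr})_+$, so that $|\nabla f|\leq C(f+e^{-jr})$. After an integration by parts, $\mathcal E=\int(|h|^2+|A|^2+|S|^2)f^2$ satisfies
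$$\mathcal E'\leq C\mathcal E+Ce^{-2jr}\vol B,\qquad\mathcal E(0)=0.$$
By the Bishop--Gromov inequality, the mean of $|h|^2$ over $B_{g(0)}(x,\rho)$, $\rho\leq1$, is then at most $C\rho^{-3}e^{2(C'-j)r}$, with $C'$ independent of $j$. Hence $|h|(x,t)\leq C\rho+C\rho^{-3/2}e^{(C'-j)r}$. Optimising in $\rho$ proves the case $k=0$, since $j$ is arbitrary. The other cases follow by interpolation.
\end{proof}

\section{A solid torus and its properties}\label{torus}

Fix a smooth non-decreasing function $\psi$ with $\psi=1$ on $(-\infty,0]$ and $\psi(x)=x^2$ for $x\geq2$. Fix a smooth concave function $\chi$ on $[0,\infty)$ with $\chi(x)=2x$ near $0$ and $\chi=1$ on $[1,\infty)$. For small $\ep>0$ put $\Psi(x)=\ep^2\psi(x/\ep)$. Then
\begin{equation}\label{Psi}
\Psi\sim\ep^2+x_+^2,\qquad0\leq\Psi'\leq C\sqrt\Psi,\qquad|\Psi''|\leq C,\qquad\Psi\Psi''-\Psi'^2\leq C\ep^2.
\end{equation}
Let $\si\in[\ep,T]$. On $\R^2\times S^1$, with coordinates $\zeta\geq-2\si$, $\theta\in\R/2\pi\Z$ and $z\in\R/\ell\Z$, we consider the smooth complete metric
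\begin{equation}\label{model}
\hat g=\frac{d\zeta^2}{b^2}+b^2d\theta^2+a^2dz^2,\qquad b^2=\Psi(\zeta)\,\chi\Big(\frac{\zeta+2\si}{\ep^2}\Big).
\end{equation}
We assume that $a=a(\zeta)$ is equal to $1$ for $\zeta\geq0$, is constant for $\zeta\leq-2\si+\ep$, and satisfies
\begin{equation}\label{acond}
\ep^{20}\leq a\leq1,\qquad|\nabla\log a|^2\leq\ep,\qquad|\nabla^k\log a|\leq C_k\quad(k\geq2).
\end{equation}
A cross-section $\{z={\rm const}\}$ is a hyperbolic cusp for $\zeta\geq2\ep$, closed off by a capped cylinder $\{\zeta\leq0\}$ of radius $\ep$ and area $4\pi\si$. We have $\Sc\geq-C$ and $|\nabla^k\Riem|\leq C_k\ep^{-2-k}$.

The Shi solution keeps the $O(2)\times O(2)$ symmetry. So it has the form $\hat g(t)=dr^2+b^2d\theta^2+a^2dz^2$, where $r$ is the distance to the axis at time $t$. We keep $\zeta$ as a time independent coordinate, and define
$$m=\int_0^rb\,dr,\qquad\xi=m+2(t-\si),\qquad\be(t)=\sqrt{\Psi(2(t-\si))}.$$
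At time zero $\xi=\zeta$. From now on $\Psi$ means $\Psi(\xi)$. Note that $\Psi\geq\be^2$, that $\be\sim\ep+(t-\si)_+$, and that $0\leq\be'\leq C$.

\begin{proposition}\label{solid}
The solution $\hat g(t)$ exists on $[0,\si+1]$. With constants depending only on $T$ and the constants in \eqref{acond}, it satisfies
\begin{itemize}
\item[(a)] $c\min(m,\Psi)\leq b^2\leq C\Psi$,
\item[(b)] $\ep^{20}\leq a\leq 1$ and $|\log a|\leq C\ep^2|\log\ep|/\Psi$,
\item[(c)] $\Sc\geq-C$ and $|\nabla^k\Riem|\leq C_k\be^{-2-k}$,
\item[(d)] $\xi\sim\zeta$ and $|\nabla^k\Riem|\leq C_k$ on $\{C\be(t_0)\leq\zeta\leq C^{-1}\}\times[0,t_0]$, for every $t_0$.
\end{itemize}
\end{proposition}

\begin{proof}
We work on a compact subinterval of $[0,\si+1]$ on which the solution exists. Existence on the whole interval then follows from (c).

The Ricci flow equation says that $\Box\log a=0$, that $\Box\log b=0$ off the axis, and that $\partial_t\,dr=(a_{rr}/a+b_{rr}/b)\,dr$. Let $q=a_r/a$. Since $\Box|\nabla\log a|^2\leq0$, the bounds $q^2\leq\ep$ and $\ep^{20}\leq a\leq1$ persist. We calculate
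$$\partial_tm=2b_r-2+qb+Q,\qquad\Delta m=2b_r+qb,\qquad\text{where }Q=\int_0^rq^2b\,dr.$$
Hence
\begin{equation}\label{xi}
\Box m=Q-2,\qquad\Box\xi=Q,\qquad|\nabla\xi|=b,\qquad0\leq Q\leq\ep m\leq C\sqrt\Psi.
\end{equation}

\claim{i} $b^2\leq C\Psi$.

Let $H=\Psi+\ep^2e^{At}$ and $f=\log(b^2/H)$. The function $f$ is bounded above, because the metrics are uniformly equivalent on our time interval. It tends to $-\infty$ at the axis, and $f\leq0$ at time zero. By \eqref{Psi} and \eqref{xi},
$$\Box f=-\frac{A\ep^2e^{At}+Q\Psi'}{H}+e^f\,\frac{H\Psi''-\Psi'^2}{H}\leq\frac{\ep^2e^{At}}H\,(Ce^f-A).$$
With $A=C$, the maximum principle gives $f\leq0$.

\claim{ii} (a) and (b) hold.

Claim (i), \eqref{Psi} and \eqref{xi} give $\Box(1/\Psi)\geq-C/\Psi$. So $20|\log\ep|e^{Ct}\ep^2/\Psi$ is an upper barrier for $-\log a$, which proves (b).

Now let $G=1/m+1/\Psi$ and $f=\log(b^2G)$. Then $f\geq0$ at time zero, $f=\log2$ on the axis, and $f\to\infty$ at spatial infinity. Where $f\leq0$ we have $b^2\leq m$, and so
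$$\Box\frac1m=\frac{2-Q}{m^2}-\frac{2b^2}{m^3}\geq-\frac\ep m.$$
At such points $\Box f=\Box\log G\geq\Box G/G\geq-C$. Hence $f\geq-Ct$, which proves (a).

\claim{iii} (c) holds.

The lower bound for $\Sc$ is preserved. From (a) and $dr=dm/b$ we get $b\geq c\min(r,\be)$. Since $|q|\leq1$, balls of radius $\rho\leq\be$ in the universal cover have volume at least $c\rho^3$.

Suppose that $\be^2|\Riem|$ has no uniform bound. Take a sequence of solutions and points $(x_j,t_j)$ at which this quantity tends to infinity and is at least half of its supremum over $[0,t_j]$. By the doubling time estimate $t_j\geq c\ep^2$, and so $t_j\geq c\be(t_j)^2$. Also $\be\sim\be(t_j)$ on $[t_j-c\be(t_j)^2,t_j]$. Rescaling the universal covers by $|\Riem|(x_j,t_j)$, we obtain in the limit a non-flat ancient solution with bounded curvature and Euclidean volume growth. Its curvature is non-negative by \cite[Corollary 2.4]{Ch}. No such solution exists, by \cite[Proposition 11.4]{Pe}. The bounds for the derivatives follow from Shi's estimates.

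\claim{iv} (d) holds.

Let $\xi_0\in[C\be(t_0),1]$, and use $y=\xi/\xi_0\in[\frac12,4]$ and $t\in[0,t_0]$ as coordinates. Here $m\geq\xi/2$, so $f=\log(b^2/\xi_0^2)$ is bounded by (a). So is $(\log a)_y$. By \eqref{xi}, both $F=f$ and $F=\log a$ solve
$$F_t=e^fF_{yy}-\frac Q{\xi_0}F_y,\qquad\text{where }\ 0\leq\frac Q{\xi_0}\leq C,\quad\Big(\frac Q{\xi_0}\Big)_y=e^f\big((\log a)_y\big)^2.$$
The initial values are $2\log y$ and $0$. The Krylov--Safonov estimate, followed by $W^{2,p}$ estimates for these equations and their $y$-derivatives, bounds all $y$-derivatives of $f$ and $\log a$ for $y\in[1,2]$.

Since $\partial_r=e^{f/2}\partial_y$, this bounds all derivatives of the curvature where $C\be(t_0)\leq\xi\leq1$. It also shows that $|\partial_t\xi|=|2b_r+qb+Q|\leq C\xi$ there. Integrating this inequality gives (d), with a larger $C$.
\end{proof}

\section{An averaging result in two dimensions}

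A family $u|dw|^2$ on a domain in $\C$ solves the Ricci flow equation when $u_t=\Delta\log u$. Fix a smooth positive radial function $u_*$ on $\C\setminus\{0\}$ with
$$u_*=1\ \text{ for }|w|\geq1,\qquad u_*=(|w|\log|w|)^{-2}\ \text{ near }0,\qquad\int_\C(u_*-1)=0.$$
Let $Z\subset\C$ be a set whose points have mutual distance at least $10$, and put $u_Z(w)=\prod_{p\in Z}u_*(w-p)$. The metric $u_Z|dw|^2$ on $\C\setminus Z$ is complete, with a hyperbolic cusp at each point of $Z$.

\begin{lemma}\label{cusps}
The Shi solution $u(t)|dw|^2$ of $u_Z|dw|^2$ exists for all time. On $[0,T]$, the function $\log(u/u_Z)$ and its covariant derivatives with respect to $u_Z|dw|^2$ are bounded independently of $Z$. For a bounded piecewise smooth domain $D$ with $\partial D\cap Z=\emptyset$,
\begin{equation}\label{area}
\frac d{dt}\int_Du=\int_{\partial D}\partial_\nu\log u+4\pi\,\#(D\cap Z).
\end{equation}
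\end{lemma}

\begin{proof}
Since $\Sc\geq-C$ is preserved, $u\leq e^{Ct}u_Z$. Choose a radial function $\underline u_*$ such that $\log\underline u_*$ is a smooth convex function of $l=-\log|w|$, which vanishes for $l\leq0$ and equals $2l-2\log l+{\rm const}$ for large $l$. The corresponding product $\underline u_Z$ satisfies $\underline u_Z\sim u_Z$ and $\Delta\log\underline u_Z\geq0$. So $\Box\log(u/\underline u_Z)\geq0$, and $u\geq cu_Z$.

The equation for $\log(u/u_Z)$ is thus uniformly parabolic with respect to $u_Z|dw|^2$. This gives the derivative bounds and long time existence. The length of the circle $|w-p|=\rho$ in this metric tends to zero with $\rho$. So the flux of $\log u$ through it has the same limit as that of $\log u_Z$, and \eqref{area} follows.
\end{proof}

\begin{lemma}\label{average}
Let $v_0|dw|^2$ be a smooth metric of bounded curvature on $\C$, with $A^{-1}\leq v_0\leq A$. Assume that for some constant $\bar v$ we have $|\int_S(v_0-\bar v)|\leq A\rho$ for all coordinate squares $S$ of side $\rho\geq1$. Then the Shi solution $v(t)|dw|^2$ exists for all time and satisfies $|\Riem|\leq C(A)/t$. Moreover $\sup|v(t)-\bar v|\to0$ as $t\to\infty$, at a rate depending only on $A$.
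\end{lemma}

\begin{proof}
The bounds $A^{-1}\leq v\leq A$ persist. So the equation is uniformly parabolic, and $|D^kv|\leq C_kt^{-k/2}$.

If the last statement fails, there are such solutions $v_j$, points $w_j$ and times $t_j\to\infty$ with $|v_j(w_j,t_j)-\bar v_j|\geq c$. A subsequence of $v_j(w_j+\sqrt{t_j}\,w,t_jt)$ converges smoothly for $t>0$ to a solution $v$. This solution attains the constant initial value $\bar v=\lim\bar v_j$ in the sense of distributions, and $v(0,1)\neq\bar v$.

The function $f=\int_0^t\log(v/\bar v)$ satisfies $|f|\leq Ct$ and $\Delta f=v-\bar v$. Hence $f_t=\alpha\Delta f$ for a function $\alpha$ with $A^{-1}\leq\alpha\leq A$. By the maximum principle $f=0$. So $v=\bar v$, a contradiction.
\end{proof}

\section{A non-uniqueness result in three dimensions}

Let $M^3$ be non-compact. We call a family of metrics $(g^s)_{s\in[0,1]}$ \emph{admissible with support $W$} if the following hold.
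\begin{itemize}
\item Each $g^s$ has bounded geometry, and its Shi solution $g^s(t)$ exists on $[0,1]$.
\item $W\subset M$ is the product of a closed rectangle, with coordinates $(x,y)$, and a circle, with coordinate $\vartheta$. Outside $W$ we have $g^s=g^0$.
\item On $W$,
$$g^s=(1+\gamma(s)\mu)(dx^2+dy^2)+d\vartheta^2,\qquad\mu=\mu_1(x)\mu_2(y).$$
Here $\gamma$ is an increasing homeomorphism of $[0,1]$, the $\mu_i\geq0$ are smooth, and $\{\mu>0\}$ is a non-empty open rectangle whose closure lies in the interior of the given one.
\end{itemize}
We extend $\mu$ by zero to $M$. By Lemma \ref{gronwall}, \eqref{interior} and the compactness of $[0,1]$, the geometry of $g^s(t)$ is bounded uniformly in $s$ and $t$, and $\sup_M|\Riem(g^s(t))|$ is continuous in $s$.

The next proposition moves the support far away while hardly changing the solutions. Property (c) is what will keep the final limit complete.

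\begin{proposition}\label{move}
Let $(g^s)$ be admissible with support $W$. Let $Y$ be compact, let $o\in Y$, and assume that $W$ lies in an unbounded component of $M\setminus Y$. Then there are $c>0$ and, for all large integers $N$, admissible families $(g^s_N)$ with supports $W_N$, such that the following hold uniformly in $s$ as $N\to\infty$.
\begin{itemize}
\item[(a)] $g_N^s=g^s$ near $Y$, and $g^s_N(t)\to g^s(t)$ smoothly on $Y\times[0,1]$.
\item[(b)] $W_N$ leaves every compact set.
\item[(c)] $d_{g_N^s(t)}(o,x)\geq c\min(N,d_{g^0}(o,x))-1$ for all $x\in M$ and $t\in[0,1]$.
\item[(d)] For each $\tau>0$ there are diffeomorphisms $\Theta=\Theta_{N,s,t}$, $t\in[\tau,1]$, such that $\sup_xd_{g^0}(\Theta x,x)\to0$ and $\Theta_*g_N^s(t)-g^s(t)\to0$ in $C^2(M)$, uniformly in $t$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $T$ with $\sqrt{4\pi T}\geq20\max(\sup\mu_1,\sup\mu_2)$. The constants $c,C,C_k$ may depend on the given data, but not on $N$ or $s$. The constants $c_N,C_N$ may also depend on $N$. No constant depends on the parameter $\ep=\ep(N)$, which is chosen after $N$ and as small as we need.

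\claim{i} There are knots $K=K_N\subset M$ with trivial normal bundle, at a fixed positive distance from $Y$ and containing points $q_N\to\infty$, with the following property. For any points $x_N$, a subsequence of $(M,N^2g^0,K,x_N)$ converges smoothly, with multiplicity one, to $(\C\times\R,|dw|^2+dz^2,Z\times\R,0)$. The points of $Z$ have mutual distance at least $10$. With $\mu_\infty=\lim\mu(x_N)$,
\begin{equation}\label{count}
\Big|\#(S\cap Z)-\frac{\mu_\infty}{4\pi T}\rho^2\Big|\leq C\rho
\end{equation}
for all coordinate squares $S$ of side $\rho\geq1$. If $\mu_\infty>0$, then the $z$-direction is the limit of the $\vartheta$-direction.

\smallskip\noindent\emph{Proof of Claim (i).}
Define points $x^{(j)}\in\{\mu_1>0\}$ by $\int_{-\infty}^{x^{(j)}}\mu_1=j\sqrt{4\pi T}/N$, and define $y^{(k)}$ in the same way from $\mu_2$. The gaps of the grid $\{(x^{(j)},y^{(k)})\}$ are at least $20/N$ and tend to zero uniformly. Discard the last row if the number of rows is odd. List the grid points as $p_1,\dots,p_n$, running through the rows in alternating directions. Add points $p_0$ and $p_{n+1}$ which prolong the first and the last row by a small fixed length.

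Let $\vartheta\in[0,\ell_0]$ parametrise the circle. The strands
$$\vartheta\mapsto\big(p_j+\kappa(\vartheta/\ell_0)(p_{j+1}-p_j),\ \vartheta\big),\qquad0\leq j\leq n,$$
join up to form one smooth embedded arc. In each cross-section they are at least $10/N$ apart. For $1\leq j<n$ their slopes tend to zero. The two remaining strands come within $O(1/N)$ of another strand only where $\kappa$ tends to $0$ or $1$, and there their slopes tend to zero too. A square of side $\rho/N$ near $(x,y)$ meets, in the limit, $\rho\mu_2(y)/\sqrt{4\pi T}+O(1)$ rows. Each of these contributes $\rho\mu_1(x)/\sqrt{4\pi T}+O(1)$ points. This gives \eqref{count}.

It remains to close up the arc. Choose a properly embedded ray from $\partial W$ to infinity which misses $Y$ and the interior of $W$. Lead the two ends of the arc, away from the coil, to the two edges of a thin ribbon around this ray. Follow these edges, and join them by a smooth arc through a point $q_N$. For fixed $q_N$, the added curves can be chosen to converge smoothly to an embedded curve as $N\to\infty$. So if $q_N\to\infty$ slowly enough, they contribute only limits in which $Z$ has at most one point. The knot is homotopic into $W$, so its normal bundle is trivial. This proves Claim (i).

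\step{Construction of the metrics}
Until the last step we work at the scale of $N^2g^0$. Take Fermi coordinates $(w,z)$ around $K$, with $|w|\leq4$ and $z\in\R/\ell\Z$, using a normal frame which rotates at a constant rate of at most $2\pi/\ell$. In these coordinates $N^2g^0$ tends to $|dw|^2+dz^2$ with all derivatives. Use a cut-off function to change it, inside the tube, to a metric $g'$ which equals $|dw|^2+dz^2$ for $|w|\leq3$. Let $d'$ be the distance of $g'$. We call a diffeomorphism $\Phi$ \emph{short} if $d'(\Phi x,x)\leq C$ for all $x$.

Let $g_e$ be the complete metric on $M\setminus K$ which equals $u_*|dw|^2+dz^2$ for $|w|\leq3$ and $g'$ elsewhere. Near $K$, with $\zeta=1/|\log|w||$ and $\theta=\arg w$,
$$g_e=\zeta^{-2}d\zeta^2+\zeta^2d\theta^2+dz^2.$$
Sets such as $\{\zeta\geq c\}$ and $\{|w|\geq1\}$ are understood to include the complement of the tube.

Replace $K\cup\{\zeta\leq2\ep\}$ by the part $\{\zeta\leq2\ep\}$ of \eqref{model}, with $2\si=3/N$ and $a=\ep^{20\kappa(-N\zeta)}$. We identify the two solid tori by a diffeomorphism which preserves $\theta$ and $z$, and preserves $\zeta$ near the boundary. This defines a smooth metric $\ti g^0$ on $M$. For $-2/N\leq\zeta\leq-1/N$ it is the flat metric $\ep^{-2}d\zeta^2+\ep^{40}dz^2+\ep^2d\theta^2$.

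Let $I$ be the arc of $K$ of length one centred at $q_N$, and let
$$W_N=\{-2/N\leq\zeta\leq-1/N,\ z\in I\}.$$
Then (b) holds. Choose bump functions $\nu_1(\zeta)$ and $\nu_2(z)$, each positive exactly on an interval, and supported in the interiors of $[-2/N,-1/N]$ and $I$. We require that $\int(\sqrt{1+\nu_1}-1)\,d\zeta=2T$ and that $\nu_2$ has mean $1$ on $\R/\ell\Z$. Define $\gamma_N(s)$ by
$$\int\big(\sqrt{1+\gamma_N(s)\nu_1}-1\big)\,d\zeta=2T\gamma(s).$$
Put $\ti g^s=\ti g^0$ outside $W_N$, and on $W_N$ put
\begin{equation}\label{new}
\ti g^s=\big(1+\gamma_N(s)\nu_1\nu_2\big)\big(\ep^{-2}d\zeta^2+\ep^{40}dz^2\big)+\ep^2d\theta^2.
\end{equation}
The new family is $g_N^s=N^{-2}\ti g^s$. It has the form required of an admissible family. We must show that its Shi solutions exist on $[0,1]$ and satisfy (a), (c) and (d).

Let $\bar g^s$ be the metric obtained by using \eqref{new} for all $z$, with $\nu_2$ replaced by its mean $1$. After reparametrising $\zeta$ in $\{\zeta<0\}$, it has the form \eqref{model} near $K$, with
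$$\si=T\gamma(s)+\frac3{2N}.$$
From now on $\si$ denotes this number. We have $|\nabla^k\log a|\leq C_{N,k}\,\ep^k|\log\ep|$. We take $\ep$ so small that this is at most $\sqrt\ep$ for $1\leq k\leq N$. Then \eqref{acond} holds with constants independent of $N$.

\claim{ii} The Shi solution of $\ti g^s$ exists up to the time $t_1=\ep^{40}\log^2\ep$. After pushing forward by short diffeomorphisms, it is at least $\frac12\ti g^0$ on $[0,t_1]$, and at time $t_1$ it differs from $\bar g^s$ by at most $\ep^{37}$. It satisfies $|\Riem|\leq1/t$ on $\{|w|\geq1\}$, and on all of $M$ at time $t_1$.

\smallskip\noindent\emph{Proof of Claim (ii).}
Rescale by $\ep^{-40}$, so that the time interval is $[0,\log^2\ep]$. With $\zeta$ as a parameter, solve
$$U_t=(\log U)_{zz}\ \text{ on }\R/\ell\Z,\qquad U(0)=1+\gamma_N(s)\nu_1\nu_2.$$
Then $1\leq U\leq C_N$. So the equation is uniformly parabolic, and $U$ converges with all derivatives to its mean $1+\gamma_N(s)\nu_1$, at a rate $e^{-c_Nt}$. Where $\nu_1=0$ we have $U=1$.

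As background take the rescaled $\ti g^0$, with its $(\zeta,z)$ part multiplied by $U$. Where $U\neq1$, the error comes only from the term $\ep^{42}(\log U)_{\zeta\zeta}$. Elsewhere it is $2\Ricci=O(\ep^{38})$. Hence $|\nabla^kE|\leq C_{N,k}\,\ep^{38}$ and $\int\sup|\Riem|\,dt\leq C_N$.

Lemma \ref{gronwall} gives $|h|\leq C_N\ep^{38}\log^2\ep$, and \eqref{interior} bounds the derivatives of $h$. The background is at least $cg'$ on $\{|w|\geq1\}$ and at least $dz^2$ on $\{|w|\leq3\}$. So the diffeomorphisms $\Phi_t$ are short. Claim (ii) follows for small $\ep$.

\smallskip
We now push the solution forward by $\Phi_{t_1}$ and reset the time $t_1$ to zero. The resulting solution is denoted by $\ti g(t)$.

\claim{iii} For large $N$, the Shi solution $g_e(t)$ exists on $[0,T+2]$ with $|\nabla^k\Riem|\leq C_k$. In the limits of Claim (i) it converges to $u(t)|dw|^2+dz^2$, with $u$ as in Lemma \ref{cusps}.

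\smallskip\noindent\emph{Proof of Claim (iii).}
Let $A$ bound the curvature of $g_e$ and, on $[0,T+2]$, that of all these product solutions and of the solution starting from (hyperbolic cusp)$\times S^1$. Suppose that $\sup|\Riem(g_e(t))|$ reaches $2A$. At the first such time choose a point $x_N$ with $|\Riem|\geq\frac32A$.

If $\zeta(x_N)\to0$ along a subsequence, then Lemma \ref{local}, applied to $g_e(t)$ and the cusp solution, gives a contradiction. Otherwise we can take a complete limit of bounded curvature based at $x_N$. By the uniqueness theorem of \cite{CZ} it is $u(t)|dw|^2+dz^2$, which is again a contradiction. The same argument gives the convergence, and proves Claim (iii).

\claim{iv} There is a $\de>0$, independent of $N$, such that $\ti g(t)$ exists on $[0,\si+\de]$. It has the form $\Phi_t^*(\bar g+h)$ for the background $\bar g(t)$ defined below, where
\begin{equation}\label{hsmall}
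|\nabla^kh|\leq C_k\be^{28}\min(\be,\sqrt t)^{-k}
\end{equation}
and the $\Phi_t$ are short. For $x'\in\{|w|\geq1\}$ and all $x\in M$,
\begin{equation}\label{dist}
d_{\bar g(t)}(x',x)\geq c\min(N^2,d'(x',x))-C.
\end{equation}

\smallskip\noindent\emph{Proof of Claim (iv).}
Let $\hat g(t)$ be the solution of Section \ref{torus} whose initial value agrees with $\bar g^s$ near $K$, and let $\be$ be as defined there. Put
$$\bar g(t)=\eta\,g_e(t)+(1-\eta)\,\hat g(t),\qquad\eta=\kappa\big(\zeta/\sqrt{\be(t)}\big).$$
Then $\bar g(0)=\bar g^s$. The two solutions agree initially on $\{C\be(t)\leq\zeta\leq C^{-1}\}$. By Claim (iii) and Proposition \ref{solid}(d), they have uniformly bounded curvature derivatives on this set up to time $t$. The region $\{0<\eta<1\}$ has distance at least $\frac12|\log\be|-C$ from the boundary of this set.

By Lemma \ref{local}, the difference $g_e-\hat g$ and its derivatives are therefore $O(\be^j)$ in that region, for every $j$. Since $\partial_t\eta$ and its derivatives are $O(1/\be)$, we get $|\nabla^kE|\leq C_k\be^{31}$. The other hypotheses of Lemma \ref{stab} follow from Proposition \ref{solid}(c) and Claim (ii), as $\be(0)=\ep$. Choosing $\de$ so that $\be(\si+\de)$ is small enough, we obtain \eqref{hsmall}.

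Define $\pi:M\to M$ by $\pi(w,z)=(\kappa(|w|-1)w,z)$ in the tube and by the identity elsewhere. Then $d'(\pi x,x)\leq2$. Let $\Gamma_t=\{\Psi\leq\ep^{9/5}\}$. By Proposition \ref{solid}(b), $a\geq\frac12$ outside $\Gamma_t$. Hence, as a map from $\bar g(t)$ to $g'$,
$$|d\pi|\leq C\ \text{ outside }\Gamma_t,\qquad|d\pi|\leq C\ep^{-20}\ \text{ on }\Gamma_t.$$
By \eqref{hsmall} we have $|X|\leq C\be^{27}t^{-1/2}$. The set $\Gamma_t$ is empty unless $\be\leq\ep^{9/10}$, in which case $\be^{27}\leq\ep^{24}$. So $|d\pi(X)|\leq Ct^{-1/2}$ everywhere, and $\Phi_t$ is short.

Finally, $|\nabla\log\Psi|\leq C$ by \eqref{Psi} and Proposition \ref{solid}(a). So a path from $x'$ which meets $\Gamma_t$ has length at least $c|\log\ep|\geq N^2$. Along any other path $|d\pi|\leq C$. This gives \eqref{dist} and proves Claim (iv).

\smallskip
Put $G_N(t)=(\Phi_\si)_*\ti g(\si+t)$ and $\Phi_t'=\Phi_{\si+t}\circ\Phi_\si^{-1}$. For $t\in[0,\de]$ we have
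\begin{equation}\label{GN}
G_N(t)=(\Phi_t')^*(\bar g+h)(\si+t),\qquad|\nabla^kh(\si+t)|\leq C_k(\ep+t)^{28-k}.
\end{equation}
Fix $t\in(0,\de]$. By Proposition \ref{solid}(a) and (c), $G_N(t)$ has uniformly bounded curvature, and every point lies within a uniformly bounded distance of $\{|w|\geq1\}$. So $G_N(t)$ has uniformly bounded geometry.

\claim{v} Take a limit as in Claim (i), with $x_N\in\{|w|\geq1\}$ and parameters $s_N\to s$. Then a subsequence of $(M,G_N(\de),x_N)$ converges to a smooth metric $v_0|dw|^2+dz^2$ on $\C\times\R$. Away from $Z\times\R$, the convergence holds in the coordinates of Claim (i). The function $v_0$ satisfies the hypotheses of Lemma \ref{average}, with $\bar v=1+\gamma(s)\mu_\infty$ and with $A$ independent of the limit.

\smallskip\noindent\emph{Proof of Claim (v).}
A subsequence converges to a complete solution $(M_\infty,G(t))$, $t\in(0,\de]$. Let $\Omega=(\C\setminus Z)\times\R$. By \eqref{GN}, $\Phi_t'$ keeps any compact subset of $\Omega$ inside the region where $\bar g=g_e$ for a definite time. After that time the geometry is bounded. So we may assume that $G_N$ also converges in $C^{10}_{loc}(\Omega)$, uniformly for $t\in[0,\de]$. This makes $\Omega$ an open subset of $M_\infty$, on which $G(t)$ extends continuously to
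$$G(0)=u(T\gamma(s))|dw|^2+dz^2.$$
If $Z$ is empty, then $|\Riem(G(t))|\leq Ct^{26}$. In this case $G$ is flat and $v_0=1$. So assume that $Z$ is not empty.

We first show that $G$ splits. For fixed $t>0$ we have $a(\si+t)\to1$ uniformly, by Proposition \ref{solid}(b). So $\bar g(\si+t)$ converges to the product of the $z$-line with a surface. This surface is obtained from $\C\setminus Z$ by cutting off each cusp and inserting a disc. In particular $M_\infty$ is diffeomorphic to $\R^3$. By \eqref{GN}, for each $t'>0$ there is a function $f$ on $(M_\infty,G(t'))$ with
$$\big||\nabla f|-1\big|+|\nabla^2f|\leq Ct'^{27}.$$
Evolve $f$ by the heat equation on $[t',\de]$. Its Hessian solves the Lichnerowicz heat equation, so $\Box|\nabla^2f|\leq2\lambda|\nabla^2f|$. By \eqref{ac2}, $e^{Ct}(\Sc+C)$ is a supersolution, with values between $1$ and $Ct^{-2}$. Hence $|\nabla^2f|\leq Ct'^{25}$ on $[t',\de]$. We also have $\Box|\nabla f|^2=-2|\nabla^2f|^2$ and $\partial_tdf=d\Delta f$.

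Letting $t'\to0$, we obtain a time independent one-form which is parallel and of length one for every $G(t)$. On $\Omega$ it is also parallel for $G(0)$. The surface factor of $G(0)$ is complete and has an end of finite area, so it is not flat. The form is therefore $\pm dz$. It follows that $\partial_tG=-\Sc\,(G-dz^2)$, and so
$$G(t)=v(w,t)|dw|^2+dz^2\quad\text{on }\Omega.$$

Moreover $M_\infty=\Sigma\times\R$, where $\Sigma$ is simply connected and non-compact, and hence conformal to a disc or to $\C$. The inclusion of $\Omega$ gives a conformal injection $\C\setminus Z\to\Sigma$. Each punctured unit disc has bounded image, so the map extends to an injective entire function, which is affine. Thus $\Sigma=\C$, and $v(\cdot,t)$ is smooth and positive across $Z$ for $t>0$. Put $v_0=v(\cdot,\de)$.

Outside the unit discs around $Z$, the curvature and its first derivative are bounded at all times. So there $\log v$ and its gradient are bounded on $[0,\de]$. For $p\in Z$, the function $w-p$ is harmonic for $v_0|dw|^2$ and bounded on $\{|w-p|\leq3\}$. The gradient estimate for harmonic functions gives $v_0\geq c$. The positive function $\log(2v_0/c)$ has bounded Laplacian with respect to $v_0|dw|^2$. Every point is at bounded distance from the complement of the unit discs, so the Harnack inequality gives $v_0\leq C$.

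It remains to calculate the mean of $v_0$. Let $D$ be the union of a square of side $\rho$ and those discs $\{|w-p|\leq2\}$, $p\in Z$, which meet it. Since $\int(u_*-1)=0$, \eqref{area} and \eqref{count} give
$$\int_Du(T\gamma(s))=(1+\gamma(s)\mu_\infty)\rho^2+O(\rho).$$
No area of $v$ concentrates at $Z$ as $t\to0$. Indeed, fix a small $\zeta_1>0$. For small $t$, $\Phi_t'$ maps $\{\zeta\leq\zeta_1\}$ into $\{\zeta\leq2\zeta_1\}$ and changes $z$ by a bounded amount. The latter set has volume at most $C\zeta_1$ per unit length, because $m\leq\xi\leq C\zeta_1$ there by Proposition \ref{solid}(d). Hence $\int_Dv(t)\to\int_Du(T\gamma(s))$ as $t\to0$. For $t>0$ we have $\frac d{dt}\int_Dv=\int_{\partial D}\partial_\nu\log v=O(\rho)$. This proves Claim (v).

\claim{vi} There are times $L_N\to\infty$ with $L_N/N\to0$, and short diffeomorphisms $F$, such that $G_N(t)$ exists and satisfies $|\Riem|\leq C/t$ on $[\de,L_N]$, and
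$$\sup_M|F_*G_N(L_N)-N^2g^s|_{N^2g^s}\to0.$$

\smallskip\noindent\emph{Proof of Claim (vi).}
By Lemma \ref{average}, each limit in Claim (v) continues for all $t\geq\de$ as a product solution $v(t)|dw|^2+dz^2$. These solutions satisfy $|\Riem|\leq C/t$ with one constant $C$. Fix $L$. The compactness and uniqueness argument of Claim (iii) shows that, for large $N$, $G_N$ exists on $[\de,L]$ with $|\Riem|\leq2C/t$, and that its limits are these product solutions.

We next find global coordinates which converge to the product coordinates. On $V=\{|w|\leq2\}$, let $(w',z')$ be the $G_N(\de)$-harmonic extension of the boundary values $(w,z)$, where $z'$ is circle valued and homotopic to $z$. The function $z\circ\Phi'_\de$ has bounded gradient and Laplacian, and differs from $z$ by a bounded amount. The geometry of $V$ is bounded, and so is the distance to $\partial V$. Hence $|z'-z\circ\Phi_\de'|\leq C$.

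In each limit, $(w',z')$ therefore differs from the product coordinates by bounded harmonic functions on (disc)$\times\R$ which vanish on the boundary. Such functions are zero. Now define $F$ to be $(w',z')$ for $|w|\leq1$ and the identity outside $V$, and interpolate with $\kappa(|w|-1)$ in between. Then $F$ is short, and in every limit it converges in $C^1_{loc}$ to the identity of $\C\times\R$. So for large $N$ it is a local diffeomorphism. It maps $V$ to $V$ and is the identity elsewhere, so it is a diffeomorphism.

In each limit, $F_*G_N(L)$ converges to $v(L)|dw|^2+dz^2$. By Claim (i), $N^2g^s$ converges to $\bar v|dw|^2+dz^2$. By Lemma \ref{average}, $\sup|v(L)-\bar v|\to0$ as $L\to\infty$, uniformly over all limits. Claim (vi) follows if $L_N\to\infty$ slowly enough.

\step{End of the proof}
Return to the original scale and the original time. We have shown that $g^s_N(t)$ exists up to a time $\tau_N\to0$. At that time, after a diffeomorphism which moves points by at most $C/N$, its $C^0$ distance to $g^s(\tau_N)$ tends to zero.

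Apply Lemma \ref{gronwall} on $[\tau_N,1]$ with the background $g^s(t)$, for which $E=0$. The solution exists up to time $1$, and $|\nabla^kh|\leq o(1)(t-\tau_N)^{-k/2}$ by \eqref{interior}. This proves (d), and also (c) for $t\geq\tau_N$.

On the time intervals of Claims (ii) and (iv), (c) follows from \eqref{dist}, because all the diffeomorphisms used are short. For Claim (ii) we use \eqref{dist} with $s=0$ and $t=0$, where $\bar g=\ti g^0$. On the interval of Claim (vi) the curvature of $G_N$ is bounded. So distances shrink by at most $CL_N$, which is $o(1)$ at the original scale. This proves (c).

For (a), we note that $|\Riem(g_N^s(t))|\leq C/t$ on a fixed neighbourhood of $Y$. This scale invariant bound holds on each of the four time intervals, by Claim (ii), \eqref{hsmall}, Claim (vi) and the estimate for $h$ above. On the second and the fourth interval, $t$ is at first measured from the starting time $t'$ of that interval. But $|\Riem|\leq C/t'$ on all of $M$ at these two times, so the doubling time estimate covers $[t',(1+c)t']$.

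By \cite[Corollary 3.2]{Ch}, a bound $C/t$ on an initial ball and a curvature bound at time zero on that ball give a uniform curvature bound on smaller balls. As $g_N^s=g^s$ near $Y$, Shi's estimates show that $g_N^s(t)$ subconverges smoothly near $Y\times[0,1]$. By (d), the limit is $g^s(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By scaling we may take $T_*=1$. We may also assume that $Y$ contains a point $o$.

Take a thin tube around a small circle in an unbounded component of $M\setminus Y$. A $C^0$-small change of $g_*$ makes the metric a flat product on a solid torus $W_1$ in this tube. Choose $\gamma(s)=s$, and choose $\mu$ with small supremum and very large Laplacian. By Lemma \ref{gronwall}, this gives an admissible family $(g_1^s)$. For some small $t_*>0$ it satisfies
\begin{equation}\label{gap}
\sup_M|\Riem(g_1^1(t_*))|\geq\sup_M|\Riem(g_1^0(t_*))|+3.
\end{equation}

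We construct admissible families $(g_k^s)$ with supports $W_k$, and compact sets $Y=Y_1\subset Y_2\subset\cdots$ whose interiors exhaust $M$, such that $W_k$ lies in an unbounded component of $M\setminus Y_k$. Given step $k$, apply Proposition \ref{move} to $(g_k^s)$ and $Y_k$. By (c), for large $N$ all balls of radius $k+1$ about $o$ in the new solutions lie in a compact set which does not depend on $N$. Enlarge this set to obtain $Y_{k+1}$. By (b), for large $N$ the new support lies in an unbounded component of $M\setminus Y_{k+1}$.

Let $(g^s_{k+1})$ be the new family, with $N$ so large that in addition, for all $s$:
\begin{itemize}
\item[(1)] On $Y_k\times[0,1]$ we have $g_{k+1}^s(t)\geq e^{-2^{-k}}g_k^s(t)$. The difference of the two solutions has $C^k$ norm at most $2^{-k}$ there, measured with $g_*$.
\item[(2)] For $t\geq t_*/k$ there is an $e^{2^{-k}}$-bi-Lipschitz diffeomorphism from $g_k^s(t)$ to $g_{k+1}^s(t)$. It moves $o$ by at most $2^{-k}$ and changes $|\Riem|$ by at most $2^{-k}$.
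\end{itemize}

By (1), $g_k^s(t)$ converges smoothly on compact subsets of $M\times[0,1]$ to a family of metrics $g^s(t)$ which solves the Ricci flow equation. On $Y_k$, its initial value is $g_k^s=g_k^0$. So $g_0=g^s(0)$ does not depend on $s$, and it equals $g_*$ on $Y$.

On $Y_k$ we have $g_j^s(t)\geq e^{-1}g_k^s(t)$ for all $j\geq k$. So for $k\geq2$, the ball of radius $k/2$ about $o$ lies in $Y_k$, both for these metrics and for $g^s(t)$. Hence $g^s(t)$ is complete for every $t\in[0,1]$. By (2), its curvature is bounded on $M\times[\tau,1]$ for every $\tau>0$.

The continuous functions $\Lambda_k(s)=\sup_M|\Riem(g_k^s(t_*))|$ converge uniformly to a function $\Lambda$, by (2). Moreover $\Lambda(1)\geq\Lambda(0)+1$ by \eqref{gap}. Clearly $\sup_M|\Riem(g^s(t_*))|\leq\Lambda(s)$. Conversely, take a point at which $\Lambda_k(s)$ is almost attained. Its successive images under the maps in (2) stay at bounded distance from $o$, and hence in a compact set. Passing to the limit, and then letting $k\to\infty$, we get
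$$\sup_M|\Riem(g^s(t_*))|=\Lambda(s).$$
This isometry invariant takes all values in an interval of length one, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alldim}]
Carry out the construction above with Euclidean $\R^3$ as $(M,g_*)$. Choose the first perturbation and the errors in (2) so small that every $g_k^s(1)$ is isometric to a metric which is $C^0$-close to the Euclidean one.

Apply Lemma \ref{gronwall} and \eqref{interior} with the static flat background. They show that the solutions $g_k^s(t)$ exist for all time, with uniformly bounded curvature for $t\geq1$. A subsequential limit extends $g^s(t)$ to $[0,\infty)$. Taking the product with Euclidean $\R^{n-3}$ does not change $\Lambda(s)$.
\end{proof}

\end{document}
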